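\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[A topological characterization of the Whitney conditions]{Milnor fibres at all scales and a topological characterization of the Whitney conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider homeomorphisms of $(\C^n,0)$ that preserve the tangency of sequences tending to the origin, for example quasiconformal ones. We prove that a family of holomorphic functions with isolated singularity is Whitney equisingular if and only if it is right-trivial by such homeomorphisms. We also prove that a right equivalence of this kind between two isolated singularities preserves the multiplicity. These results hold in all dimensions. They follow from a criterion for Teissier's condition (c), valid for arbitrary singularities, and from a formula that distributes the Euler characteristic of the Milnor fibre among the scales $|f|=|x|^k$.
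\end{abstract}

\maketitle

\section{Introduction}
Let $f:(\C^n,0)\to(\C,0)$ be a holomorphic germ with an isolated critical point, and let $\mu^{(j)}$ be the Milnor number of its restriction to a generic $j$-plane. By the L\^e-Greuel formula \cite{Greuel,Le}, a generic linear form has $\mu^{(n)}+\mu^{(n-1)}$ critical points on the Milnor fibre of $f$. Up to a universal constant, this number is also the limit of the total curvature of the fibre \cite{Langevin}. Dutertre \cite{Dutertre} found real stratified analogues of these facts. He deduced that the densities of the Lipschitz-Killing measures of a subanalytic germ are the differences $\sigma_k-\sigma_{k+1}$ of the polar invariants of Comte and Merle.

These numbers are studied because they control equisingularity. The polar invariants vary continuously along the strata of a Verdier stratification \cite{ComteMerle}. By results of Teissier \cite{Teissier} and Brian\c{c}on-Speder \cite{BS2}, a family $F(x,t)=f_t(x)$ of isolated singularities is Whitney equisingular if and only if $\mu^*=(\mu^{(n)},\ldots,\mu^{(1)})$ is constant, and if and only if it satisfies Teissier's condition
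$$|\partial_tF|\le C\,|x|\,|\partial_xF|. \eqno({\rm c})$$
However, these invariants are defined with linear sections, as is the general criterion of L\^e and Teissier \cite{LeTeissier}, and homeomorphisms do not respect linear sections.

Two classical problems ask how much of this information is nevertheless topological. Teissier \cite{Teissier} conjectured that $\mu^*$ is constant in a topologically trivial family, and Brian\c{c}on and Speder \cite{BS1} gave a counterexample. Zariski \cite{Zariski} asked whether the multiplicity $\mu^{(1)}+1$ is a topological invariant. This is true in families, by a theorem of Fern\'andez de Bobadilla and Pe{\l}ka \cite{BP}, but topologically right equivalent isolated singularities of multiplicities $2$ and $3$ were recently announced in \cite{OpenAI}. Both problems therefore need a condition on the homeomorphism.

For the first problem, Neumann and Pichon \cite{NP} showed that a family of normal surface singularities with constant Lipschitz geometry is Zariski equisingular. For the second one, the multiplicity is preserved by homeomorphisms that are differentiable in both directions \cite{GauLipman} and by bi-Lipschitz right-left equivalences \cite{RT}. It is also preserved by right equivalences $h$ for which $|h(x)|/|x|$ is bounded above and below \cite{CMT}; see \cite{Sampaio2} for extensions. For bi-Lipschitz maps that only preserve the zero sets, Sampaio \cite{Sampaio3} settled the case $n\le4$.

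In this paper, we treat both problems under a single condition, which turns out to be necessary as well as sufficient for the first one. Two sequences $x_i,y_i\to0$ in $\C^n\setminus\{0\}$ are \emph{tangent} if $|x_i-y_i|=o(|x_i|)$. Let $H(x,t)=(h_t(x),t)$ be a germ of homeomorphism of $(\C^n\times\C^p,0)$ with $h_t(0)=0$. We say that $H$ \emph{preserves tangency} if, whenever $t_i\to0$, the sequences $x_i,y_i$ are tangent exactly when the sequences $h_{t_i}(x_i),h_{t_i}(y_i)$ are. For $p=0$ this is a condition on a single homeomorphism $h$. Bi-Lipschitz maps and quasiconformal maps satisfy it. It involves no differentiability, and it does not bound $|h(x)|/|x|$, as the maps $x\mapsto|x|^{a-1}x$, $a>0$, show.

Our main result (Theorem \ref{MainTh}) says that for a family of isolated singularities
$$\mu^*(f_t)\hbox{ is constant}\iff f_t=f_0\circ h_t\hbox{ for some $H$ that preserves tangency.}$$
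For arbitrary singularities, such homeomorphisms preserve condition (c) among equimultiple families (Theorem \ref{Invariance}). Our second result (Theorem \ref{Mult}) says that two isolated singularities with $f=g\circ h$, where $h$ preserves tangency, have the same multiplicity. In particular, the multiplicity and Whitney equisingularity are invariants of quasiconformal right equivalence. All these statements concern homeomorphisms that preserve the functions. For homeomorphisms of the zero sets we obtain less (Theorem \ref{Sets}), and we do not settle the metric Zariski conjecture of \cite{Sampaio3}.

The method is to study $f_t^{-1}(\delta)\cap B_\epsilon$ for $|\delta|=\epsilon^k$ and all $k$, instead of $|\delta|\ll\epsilon$ only. We define a set $Q(F)$ of critical exponents $k$, modelled on Teissier's polar quotients \cite{Teissier1}. We prove that (c) holds if and only if $Q(F)$ is finite (Theorem \ref{Criterion}), and that $Q(F)$ is detected by local Euler characteristics. For a single germ with Milnor fibre $M_f$, these Euler characteristics give integers $e_k(f)$ such that (Theorem \ref{Formula})
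$$\chi(M_f)=\sum_{k\in Q(f)}k\,e_k(f).$$
This is a relative of A'Campo's formula \cite{ACampo}. We show that our homeomorphisms preserve both $e_k$ and $ke_k$, and hence the exponent $k$ when $e_k\ne0$.

Section 2 is devoted to the criterion for (c) and Section 3 to the Euler characteristics. The multiplicity is treated in Section 4 and the Whitney conditions in Section 5.

\section{Lemmas on limits of rescaled graphs}
In this section, we describe the limits of a family under rescaling and we characterize condition (c).

By a \emph{family} we mean a holomorphic germ $F:(\C^n\times\C^p,0)\to(\C,0)$, $p\ge0$, with $F(0,t)=0$ and $f_0\not\equiv0$, where $f_t=F(\cdot,t)$. The singularities are arbitrary. The family is \emph{equimultiple} if the order of $f_t$ at $0$ does not depend on $t$. We write $\langle x,\xi\rangle=\sum x_i\xi_i$, and we refer to \cite{DM} for the Curve Selection Lemma and Hardt's theorem.

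\begin{definition}
We denote by $Q(F)$ the set of quotients $\ord(F\circ\gamma)/\ord x$, where $\gamma(\tau)=(x(\tau),t(\tau))$ is a real analytic arc such that $\gamma(0)=0$, $F\circ\gamma\not\equiv0$, and $|x|\,|\partial_xF|/|F|$ is bounded along $\gamma$.
\end{definition}

A generic line in $\{t=0\}$ shows that $Q(F)$ contains the order of $f_0$.

Let us fix a holomorphic arc $t(\tau)$ with $t(0)=0$ and an integer $q\ge1$. For $y=(x,u)\in\C^n\times\C^p$, we put
$$\Phi_\tau(y)=F\big(\tau^qx,\,t(\tau)+\tau u\big).$$
Let $\zeta=(\xi,\eta)$ be the coordinates dual to $(x,u)$. For a rational number $\lambda\ge0$, let $\Lambda_\lambda$ be the set of finite limits $(y,\zeta,s)$ of sequences
$$\big(y_i,\ \tau_i^{-\lambda}d\Phi_{\tau_i}(y_i),\ \tau_i^{-\lambda}\Phi_{\tau_i}(y_i)\big),\qquad\tau_i\to0^+.$$
The group $\C^*$ acts by $a\cdot(y,\zeta,s)=(y,a\zeta,as)$.

\begin{lemma}\label{Chain}
Each $\Lambda_\lambda$ is an algebraic set of pure dimension $n+p$, possibly empty, on whose regular part the form $ds-\zeta\,dy$ vanishes. For every integer $N\ge1$, there are rational numbers $0=\lambda_0<\cdots<\lambda_l=N$ such that $\Lambda_\lambda$ is a fixed set $L_j$ for $\lambda_{j-1}<\lambda<\lambda_j$. Moreover $s=0$ on $L_j$, and
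$$L_j=\lim_{a\to\infty}a\cdot\Lambda_{\lambda_{j-1}}=\lim_{a\to0}a\cdot\Lambda_{\lambda_j}.$$
\end{lemma}
\proof The coefficients of $\Phi_\tau$ as a series in $\tau$ are polynomials in $y$. The terms of order greater than $N$ in $\tau$ do not affect $\Lambda_\lambda$ for $\lambda\le N$, so we may suppose that $\Phi$ is a polynomial in $(\tau,y)$.

Let $\Gamma_\tau$ be the projective closure of the graph of $(d\Phi_\tau,\Phi_\tau)$. For small $\tau\neq0$, its Chow coordinates are given by polynomials $c_I(\tau)$. Those of $a\cdot\Gamma_\tau$ are $a^{w_I}c_I(\tau)$, for some integers $w_I$. So the cycles $\tau^{-\lambda}\cdot\Gamma_\tau$ converge. The non-zero coordinates of the limit are the leading coefficients of the $c_I$ for which $\ord c_I-\lambda w_I$ is minimal. Convergence of cycles implies Hausdorff convergence of their supports, so $\Lambda_\lambda$ is the affine part of the support of this limit.

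Outside finitely many rational values of $\lambda$, the set of minimizing indices $I$ is locally constant and all its elements have the same weight $w_I$. The limit cycle is then locally constant and $\C^*$-invariant. At any $\lambda$, letting $a\to0$ keeps the minimizing indices of smallest weight, and these are the minimizing indices just below $\lambda$. In the same way $a\to\infty$ gives the limit cycle just above $\lambda$.

The form $ds-\zeta\,dy$ vanishes on each rescaled graph, hence on the limit, by the specialization principle for Lagrangian varieties \cite{Sabbah}. Evaluating it on the generator of the $\C^*$-action gives $s=0$ on $L_j$. \endproof

\begin{lemma}\label{Growth}
Assume that $Q(F)$ is finite. For every $C>0$ there is $C'>0$ such that, at the points of $\Lambda_\lambda$ with $x\ne0$,
$$|x|\,|\xi|\le C|s|\quad\Longrightarrow\quad|s|\le C'|x|^{\lambda/q}.$$
\end{lemma}
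\proof On the set $A=\{F\neq0,\ |x||\partial_xF|\le2C|F|\}$, consider the subanalytic function
$$\min_{k\in Q(F)}\max\big(|F|/|x|^k,\ |x|^k/|F|\big).$$
It is bounded along each analytic arc in $A$ tending to $0$, by the definition of $Q(F)$. By curve selection, it is bounded near $0$ by a constant $C'$.

Now take a point of $\Lambda_\lambda$ as in the statement, with $s\ne0$. It comes from a sequence of points of $A$ at which the norm of the first variable is equivalent to $\tau_i^q|x|$ and $|F|$ is equivalent to $\tau_i^\lambda|s|$. After extraction, the minimum is attained for a fixed $k$. This forces $kq=\lambda$ and $|s|\le C'|x|^k$. \endproof

The next lemma is the heart of the criterion. It states that all the limits are weighted homogeneous and independent of the parameters.

\begin{lemma}\label{Homog}
Assume that $Q(F)$ is finite. Then at the points of $\Lambda_\lambda$ with $x\ne0$, we have
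$$\eta=0\qquad\hbox{and}\qquad q\langle x,\xi\rangle=\lambda s. \eqno(1)$$
\end{lemma}
\proof We argue by induction along the chain $\Lambda_{\lambda_0},L_1,\Lambda_{\lambda_1},L_2,\ldots$ of Lemma \ref{Chain}. The first set is $\{\zeta=0,\ s=0\}$, so it satisfies (1). Suppose that $\Lambda_{\lambda_{j-1}}$ satisfies (1). These equations are $\C^*$-invariant, and $s=0$ on $L_j$. Therefore
$$\eta=0\quad\hbox{and}\quad\langle x,\xi\rangle=0\qquad\hbox{on }L_j\cap\{x\neq0\}. \eqno(2)$$
This is (1) for $\lambda_{j-1}<\lambda<\lambda_j$. It remains to treat $\lambda=\lambda_j$. Put $k=\lambda/q$.

Let $\Lambda$ be an irreducible component of $\Lambda_\lambda$ not contained in $\{x=0\}$, and let $S$ be the closure of its projection to the $y$-space. Since $ds=\zeta\,dy$ on $\Lambda$, near a general point we have $s=g(y)$ and $\zeta_{|T_yS}=dg(y)$, where $g$ is a branch of an algebraic function on $S$. The triples satisfying these two equations form a manifold of dimension $n+p$. Hence they all belong to $\Lambda$, and the same holds for the analytic continuations of $g$.

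In particular, if $\omega$ is conormal to $S$ at a general point $y$, then $(y,\zeta+\omega/a,s)\in\Lambda$ for every $a\neq0$. Acting by $a$ and letting $a\to0$, we get $(y,\omega,0)\in L_j$. By (2), the Euler field $\sum x_i\partial_{x_i}$ and the fields $\partial_{u_i}$ are tangent to $S$. So $S=S_0\times\C^p$, where $S_0$ is a cone of dimension $d\ge1$. To obtain (1) on $\Lambda$, it is now enough to prove that $g$ is independent of $u$ and homogeneous of degree $k$ in $x$. We may suppose that $g\not\equiv0$.

Choose linear coordinates $x=(x',x'')$, $x'\in\C^d$, such that the projection $S_0\to\C^d$ is finite. Then $|x|/|x'|$ is bounded on $S_0\setminus\{0\}$. We regard $x''$ and $g$ as algebraic functions of $(x',u)$, and we use the points of $\Lambda$ given by
$$\zeta=(\partial_{x'}g,\,0,\,\partial_ug),\qquad s=g.$$
Write $x'=\rho\,(1,\theta)$ with $\theta\in\C^{d-1}$. Then $\rho^{-k}g$ is an algebraic function on
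$$P=\PP^1_\rho\times(\PP^1)^p_u\times\C^{d-1}_\theta .$$
We claim that each of its branches is bounded near a general point of any irreducible hypersurface $D\subset P$ that dominates $\C^{d-1}$. Let $z$ be a reduced local equation of $D$ at such a point. By Puiseux's theorem, the branch of $g$ is the product of $z^\nu$, $\nu\in\mathbb{Q}$, by a unit that is holomorphic in a root of $z$ and in coordinates along $D$.

Suppose first that $D$ is one of $\{\rho=0\}$, $\{\rho=\infty\}$, $\{u_i=\infty\}$. The fields $\rho\partial_\rho$ and $\partial_{\theta_i}$ are tangent to $D$, so the derivatives of $\log g$ along them are bounded. The fields $\rho\,\partial_{x'_i}$ are combinations of these fields with bounded coefficients. Hence $|x||\xi|\le C|g|$, and Lemma \ref{Growth} shows that $\rho^{-k}g$ is bounded.

Suppose next that $D$ is another hypersurface and that $\nu<0$. As we approach a general point of $D$, the number $a=z/(\nu g)$ tends to $0$, and we have $a\zeta\to dz$ and $ag\to0$. So $(y,dz,0)\in L_j$ for a point $y$ of $S$ above this point. By (2), the functions $\rho\partial_\rho z$ and $\partial_{u_i}z$ vanish on $D$. Thus $D$ is a union of fibres of $P\to\C^{d-1}$, and it cannot dominate $\C^{d-1}$. This proves the claim.

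The coefficients of the minimal polynomial of $\rho^{-k}g$ are therefore rational functions on $P$ with no pole on a general fibre of $P\to\C^{d-1}$. These fibres are compact and connected, so $\rho^{-k}g$ depends only on $\theta$. \endproof

\begin{theorem}\label{Criterion}
A family $F$ satisfies condition {\rm(c)} near $0$ if and only if $Q(F)$ is finite. In this case $F$ is equimultiple.
\end{theorem}
\proof Suppose that $Q(F)$ is finite and that (c) fails. There is an analytic arc $(x(\tau),t(\tau))$ through $0$ along which $\partial_tF\not\equiv0$ and $|x||\partial_xF|=o(|\partial_tF|)$. Since $\partial_tF(0,t)=0$, we have $x\not\equiv0$. Put $q=\ord x$ and $\lambda=1+\ord\partial_tF$. Along the arc, $|x||\partial_xF|=O(\tau^\lambda)$ and
$$\tau\frac{dF}{d\tau}=O\big(|x||\partial_xF|+\tau|\partial_tF|\big)=O(\tau^\lambda),$$
so $F=O(\tau^\lambda)$. The points $y=(\tau^{-q}x(\tau),0)$ then give a point of $\Lambda_\lambda$ with $x\ne0$ and $\eta=\lim\tau^{1-\lambda}\partial_tF\ne0$. This contradicts Lemma \ref{Homog}.

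Conversely, suppose that (c) holds for $|x|,|t|\le\epsilon$. For $K>0$ and $0<r\le\epsilon$, let $A_{K,r}$ be the set of $(x,t)$ such that $|x|=1$, $|t|\le\epsilon$, $F(rx,t)\ne0$ and $r|(\partial_xF)(rx,t)|\le K|F(rx,t)|$. These sets form a globally subanalytic family of subsets of a fixed compact set. By Hardt's theorem, each has at most $N$ connected components, and two points in the same component are joined by an arc taken from a fixed subanalytic family. By the Cauchy-Crofton formula, these arcs have length at most $L$. Here $N$ and $L$ do not depend on $K$ or $r$.

By (c), the differential of $(x,t)\mapsto\log F(rx,t)$ is bounded on $A_{K,r}$ independently of $r$. So on each component, $|F(rx,t)|$ varies by a factor bounded independently of $r$. If $Q(F)$ had $N+1$ elements, the corresponding arcs would give $N+1$ points of $A_{K,r}$, for some $K$ and all small $r$, at which $|F|$ is comparable to $N+1$ different powers of $r$. This is impossible.

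Finally, let $m$ be the order of $f_t$ for generic $t$ and let $F_m$ be the part of degree $m$ in $x$ of $F$. Rescaling $x$ shows that $F_m$ satisfies (c). So its vector of coefficients $v(t)$ satisfies $|\partial_tv|\le C'|v|$, and $v(0)\ne0$ by Gronwall's lemma. \endproof

For $p=0$ condition (c) is empty, so $Q(f)$ is finite for every germ $f$.

\section{The Euler characteristic of the Milnor fibre, scale by scale}
In this section, we read the set $Q(F)$ from Euler characteristics, and we establish the formula for $\chi(M_f)$.

We first recall the specialization theorem. A complex constructible function $\varphi$ on a manifold is in a unique way a locally finite combination of local Euler obstructions ${\rm Eu}_Z$ of irreducible subvarieties. Its characteristic cycle is defined by linearity from ${\rm CC}({\rm Eu}_Z)=(-1)^{\dim Z}[T^*_Z]$, where $T^*_Z$ is the conormal space of $Z$. Let $\varphi_\tau$ be the slices of a constructible function on the product of the manifold with a disc. Then
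$$\psi(z)=\int_{B_\epsilon(z)}\varphi_\tau\,d\chi,\qquad0<|\tau|\ll\epsilon\ll1,$$
is a constructible function and, by \cite{Sabbah} (see also \cite{Kennedy}),
$${\rm CC}(\psi)=\lim_{\tau\to0}{\rm CC}(\varphi_\tau). \eqno(3)$$

We call \emph{scale} a triple $(t(\tau),q,\lambda)$, made of a holomorphic arc with $t(0)=0$ and two positive integers. To a scale we attach the smooth hypersurfaces
$$W_\tau=\big\{(x,s)\in\C^n\times\C^*\ \vert\ F(\tau^qx,t(\tau))=s\tau^\lambda\big\},\qquad\tau\ne0,$$
and the function
$$\Psi^F_{t,q,\lambda}(x,s)=\chi\big(W_\tau\cap B_\epsilon(x,s)\big),\qquad0<|\tau|\ll\epsilon\ll1.$$
This function is unchanged when $\tau$ is replaced by a power of $\tau$. By (3), the limit of the conormal spaces of the $W_\tau$ is a union $\bigcup T^*_{Z_i}$, and
$$\Psi^F_{t,q,\lambda}=\sum_i(-1)^{n-\dim Z_i}\,m_i\,{\rm Eu}_{Z_i},\qquad m_i>0. \eqno(4)$$
As in Lemma \ref{Chain}, truncating the series in $\tau$ does not change this limit. So the $Z_i$ are algebraic and finite in number.

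\begin{lemma}\label{Detect}
A number $k$ belongs to $Q(F)$ if and only if there are a scale with $\lambda/q=k$ and a point $x\ne0$ such that $s\mapsto\Psi^F_{t,q,\lambda}(x,s)$ is not constant.
\end{lemma}
\proof We work over $\{x\ne0\}$. By (4) and the independence of Euler obstructions, $\Psi^F_{t,q,\lambda}$ is independent of $s$ if and only if each $Z_i$ is a product with $\C^*$. This means that every limit of conormal vectors to the $W_\tau$ has zero $ds$-component. The conormal line of $W_\tau$ is spanned by $(\tau^{q-\lambda}\partial_xF,-1)$. So $\Psi^F_{t,q,\lambda}$ depends on $s$ if and only if $\tau^{q-\lambda}\partial_xF$ stays bounded along some sequence $(x_i,s_i)\in W_{\tau_i}$, $\tau_i\to0$, that converges in $(\C^n\setminus\{0\})\times\C^*$.

By curve selection, such a sequence can be replaced by an analytic arc. The corresponding arc $(\tau^qx,t(\tau))$ shows that $\lambda/q\in Q(F)$. Conversely, an arc $\gamma$ as in the definition of $Q(F)$ gives such a sequence, with $q=\ord x$ and $\lambda=\ord(F\circ\gamma)$. \endproof

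For the rest of this section $p=0$ and $F=f$. The function attached to a scale depends only on $k=\lambda/q$, and we denote it by $\Psi_k$ or $\Psi^f_k$. The map $(x,s)\mapsto(a^qx,a^\lambda s)$ sends $W_\tau$ to $W_{\tau/a}$, so it leaves $\Psi_k$ invariant. Hence
$$\nu_k(x)=\int_{\C^*}\Psi_k(x,s)\,d\chi(s),\qquad x\neq0,$$
defines a constructible function on $\PP^{n-1}$. We put
$$e_k(f)=\int_{\PP^{n-1}}\nu_k\,d\chi,\qquad\chi_k(f)=\int_{\C^n\setminus\{0\}}\Psi_k(x,1)\,d\chi(x).$$
Since $\chi(\C^*)=0$, Lemma \ref{Detect} gives $e_k(f)=0$ for $k\notin Q(f)$.

\begin{lemma}\label{Slope}
We have $\chi_k(f)=k\,e_k(f)$.
\end{lemma}
\proof Write $k=b/d$ in lowest terms, and fix $v\ne0$. The function $\Psi_k(\rho v,s)$ on $\C^*\times\C^*$ is constant on each curve $s^d=c\rho^b$. So it is the sum of a constant and of finitely many characteristic functions of such curves, with coefficients $n_c$. Its integral in $s$ for $\rho=1$ is $d\sum n_c$, and its integral in $\rho$ for $s=1$ is $b\sum n_c$. Thus the integral of $\Psi_k(\cdot,1)$ on $\C^*v$ is $k\nu_k(v)$. We conclude by Fubini's theorem for the map $\C^n\setminus\{0\}\to\PP^{n-1}$. \endproof

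\begin{theorem}\label{Formula}
For every non-zero germ $f:(\C^n,0)\to(\C,0)$, we have
$$\chi(M_f)=\sum_{k\in Q(f)}k\,e_k(f).$$
\end{theorem}
\proof Let $V_\tau=\{x\ \vert\ f(\tau^qx)=\tau^\lambda\}$. A point $(a^qx,a^\lambda)$ lies in $W_\tau$ if and only if $x\in V_{a\tau}$. So near $s=1$, the set $W_\tau$ fibres over a small disc of values of $a$, with fibres $V_{a\tau}$. It follows that $\Psi_k(x,1)=\chi(V_\tau\cap B_\epsilon(x))$ for $0<|\tau|\ll\epsilon\ll1$. Consequently, if $R$ is outside a discrete set and $\tau$ is small enough,
$$\chi(V_\tau\cap B_R)=\int_{B_R}\Psi_k(x,1)\,d\chi(x). \eqno(5)$$

For $\delta,r>0$, put $c(\delta,r)=\chi(f^{-1}(\delta)\cap B_r)$. Let $r_0$ be small. By Hardt's theorem, there are finitely many functions $r_j(\delta)\sim c_j\delta^{1/k_j}$, with $c_j>0$ and $k_j>0$ rational, such that for small $\delta$ the function $c(\delta,\cdot)$ on $]0,r_0]$ jumps only at the points $r_j(\delta)$. This function is zero for small $r$ and equals $\chi(M_f)$ at $r_0$.

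For a positive rational $k$, the sum of the jumps with $k_j=k$ is
$$c(\delta,R\delta^{1/k})-c(\delta,\epsilon\delta^{1/k}),$$
where $R$ is large, $\epsilon$ is small and $\delta\to0$. By (5) with $\delta=\tau^\lambda$, this is the integral of $\Psi_k(\cdot,1)$ on $\{\epsilon<|x|\le R\}$. The links of complex algebraic sets at $0$ and at infinity have zero Euler characteristic, so this integral is $\chi_k(f)$. Hence $\chi(M_f)=\sum_k\chi_k(f)$, and Lemma \ref{Slope} applies. \endproof

For instance, if $f=x^a+y^b$ with $2\le a<b$, then $e_a=1$ and $e_b=1-a$, which gives $\chi(M_f)=a+b-ab$.

\section{Invariance of the multiplicity}
In this section, we show that homeomorphisms that preserve tangency transport the functions $\Psi$. We pass to limits of rescaled maps, as Sampaio did for bi-Lipschitz maps in \cite{Sampaio1}.

\begin{lemma}\label{Transport}
Let $F$ and $G$ be equimultiple families of multiplicities $m$ and $m'$ such that $F=G\circ H$, where $H$ preserves tangency. Let $(t(\tau),q,\lambda)$ be a scale such that $q'=qm/m'$ is an integer. Then there is a homeomorphism $\phi$ of $\C^n\setminus\{0\}$ such that
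$$\Psi^F_{t,q,\lambda}(x,s)=\Psi^G_{t,q',\lambda}(\phi(x),s)\qquad\hbox{for all }x\ne0,\ s\ne0.$$
\end{lemma}
\proof Give $\C^n\setminus\{0\}$ the complete metric $|dx|/|x|$. Dilations are isometries, and two sequences are tangent if and only if their distance tends to $0$. So the hypothesis on $H$ means that for every $\epsilon>0$, there are $\epsilon'>0$ and a neighborhood of the origin of $\C^n\times\C^p$ in which $h_t$ and $h_t^{-1}$ send $\epsilon'$-close points to $\epsilon$-close points.

Choose a unit vector $v$ and a sequence $\tau_i\to0^+$. Put
$$t_i=t(\tau_i),\qquad r_i=|h_{t_i}(\tau_i^qv)|,\qquad\phi_i(x)=r_i^{-1}h_{t_i}(\tau_i^qx).$$
The maps $\phi_i$ and $\phi_i^{-1}$ have the same property of continuity, and $|\phi_i(v)|=1$. By the Arzel\`a-Ascoli theorem, after extraction, they converge locally uniformly to a homeomorphism $\phi$ and its inverse.

The functions $\tau_i^{-qm}F(\tau_i^qx,t_i)$ and $r_i^{-m'}G(r_ix,t_i)$ converge to the initial forms of $f_0$ and $g_0$. Take $x$ such that the first form does not vanish at $x$ and the second does not vanish at $\phi(x)$. The identity $F(\tau_i^qx,t_i)=G(r_i\phi_i(x),t_i)$ shows that $r_i/\tau_i^{q'}$ has a finite non-zero limit. We may therefore replace $r_i$ by $\tau_i^{q'}$. Then $\Theta_i(x,s)=(\phi_i(x),s)$ maps the hypersurface $W_{\tau_i}$ of $F$ to the hypersurface $W'_{\tau_i}$ of $G$.

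Choose small balls $B_1,B_3$ centered at $(x,s)$ and $B_2,B_4$ centered at $(\phi(x),s)$ such that, for large $i$,
$$\Theta_i(B_1)\subset B_2\subset\Theta_i(B_3)\subset B_4,$$
and intersect these four sets with $W'_{\tau_i}$. For large $i$, the inclusions of the first set in the third and of the second in the fourth are inclusions between two representatives of a Milnor fibre. They induce isomorphisms in cohomology. Hence so does the middle inclusion, and the two Euler characteristics are equal. \endproof

The map $\phi$ need not send lines to lines, so the invariance of $e_k$ requires an argument. For the characteristic function of a hypersurface cone, a result like (ii) below appears in \cite{FJS}.

\begin{lemma}\label{Cones}
Let $\alpha$ and $\beta$ be complex algebraically constructible functions on $\C^n\setminus\{0\}$ such that $\alpha=\beta\circ\phi$ for a homeomorphism $\phi$.
\begin{itemize}
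\item[(i)] They have the same Euler integral on $\C^n\setminus\{0\}$.
\item[(ii)] If both are $\C^*$-invariant, they have the same Euler integral on $\PP^{n-1}$.
\end{itemize}
\end{lemma}
\proof For a variety $S$ of pure dimension, let $\iota_S(x)$ be the Euler characteristic of the local rational intersection cohomology of $S$ at $x$. This constructible function equals $1$ at smooth points, and its integral is the Euler characteristic of $IH^*(S)$. Both $\iota_S$ and $IH^*(S)$ are topological invariants \cite{GM}.

The map $\phi$ sends the closure of $\{\alpha\ne0\}$ onto that of $\{\beta\ne0\}$. So it sends each irreducible component $S$ of the first set onto an irreducible component $S'$ of the second (\cite{GauLipman}, Lemma A8). The generic value $c$ of $\alpha$ on $S$ is the generic value of $\beta$ on $S'$. We subtract $c\,\iota_S$ from $\alpha$ and $c\,\iota_{S'}$ from $\beta$. By induction on the supports, we are reduced to the case $\alpha=\iota_S$, $\beta=\iota_{S'}$, where (i) is clear.

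In case (ii), $S$ is a $\C^*$-bundle over a projective variety $\PP S$, and $\iota_S$ is the pull-back of $\iota_{\PP S}$. The Gysin sequence and the hard Lefschetz theorem \cite{BBD} give
$$\dim IH^j(S)=\dim IH^j(\PP S)-\dim IH^{j-2}(\PP S),\qquad j\le\dim\PP S.$$
With Poincar\'e duality, these equalities determine all the intersection Betti numbers of $\PP S$ from those of $S$. So $IH^*(\PP S)$ and $IH^*(\PP S')$ have the same Euler characteristic. \endproof

\begin{theorem}\label{Mult}
Let $f,g:(\C^n,0)\to(\C,0)$ be non-zero holomorphic germs such that $f=g\circ h$, where $h$ is a germ of homeomorphism that preserves tangency. Assume that $f$ and $g$ have isolated critical points, or that $\chi(M_f)\ne0$. Then $f$ and $g$ have the same multiplicity.
\end{theorem}
\proof Let $m$ and $m'$ be the multiplicities. Suppose that $\chi(M_f)\ne0$. By Theorem \ref{Formula}, there is $k$ with $e_k(f)\ne0$. Put $k'=km'/m$. Lemma \ref{Transport} gives $\Psi^f_k(x,s)=\Psi^g_{k'}(\phi(x),s)$. We apply Lemma \ref{Cones} (i) to the restrictions of these functions to $s=1$, and (ii) to their integrals in $s$. We obtain
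$$\chi_k(f)=\chi_{k'}(g)\qquad\hbox{and}\qquad e_k(f)=e_{k'}(g).$$
By Lemma \ref{Slope}, $k=k'$, and so $m=m'$.

If the critical points are isolated and $\chi(M_f)=1+(-1)^{n-1}\mu(f)$ vanishes, then $\mu(f)=1$. The Milnor number is a topological invariant \cite{Teissier}, so both germs are Morse and $m=m'=2$. \endproof

The non-vanishing of the Euler characteristic of a Milnor fibre was used in a similar role by Fernandes and Sampaio \cite{FS}, for homogeneous polynomials.

\section{A topological characterization of the Whitney conditions}
In this section, we combine the previous results to prove the main theorem. We begin with arbitrary singularities.

\begin{theorem}\label{Invariance}
Let $F$ and $G$ be families such that $F=G\circ H$, where $H$ preserves tangency. If $G$ satisfies {\rm(c)} and $F$ is equimultiple, then $F$ satisfies {\rm(c)}.
\end{theorem}
\proof By Theorem \ref{Criterion}, $G$ is equimultiple and $Q(G)$ is finite. Let $m$ and $m'$ be the multiplicities of $F$ and $G$. Let $k\in Q(F)$, and take a scale that detects $k$ as in Lemma \ref{Detect}. After replacing $\tau$ by $\tau^{m'}$, we can apply Lemma \ref{Transport}. It shows that $\Psi^G_{t,q',\lambda}(x,s)$ depends on $s$ for some $x\ne0$. By Lemma \ref{Detect} again, $km'/m\in Q(G)$. Thus $Q(F)$ is finite, and Theorem \ref{Criterion} gives (c). \endproof

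\begin{theorem}\label{MainTh}
Let $F$ be a family such that $f_0$ has an isolated critical point, and let $Y=\{0\}\times\C^p$. The following conditions are equivalent near the origin.
\begin{itemize}
\item[(i)] The partition $\{F^{-1}(0)\setminus Y,\,Y\}$ is a Whitney stratification.
\item[(ii)] The sequence $\mu^*(f_t)$ is constant.
\item[(iii)] The set $Q(F)$ is finite.
\item[(iv)] There is a germ of homeomorphism $H(x,t)=(h_t(x),t)$ such that $f_t=f_0\circ h_t$ and $|h_t(x)-x|\le C|t||x|$.
\item[(v)] There is a germ of homeomorphism $H(x,t)=(h_t(x),t)$ that preserves tangency, such that $f_t=f_0\circ h_t$.
\end{itemize}
They also hold whenever $F=G\circ H$, where $H$ preserves tangency and $G$ is a $\mu^*$-constant family of isolated singularities.
\end{theorem}
\proof Conditions (i) and (ii) are equivalent to (c) by \cite{Teissier,BS2}, and (c) is equivalent to (iii) by Theorem \ref{Criterion}.

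The construction of (iv) from these conditions is classical. Since $\mu$ is constant, $\partial_xF$ vanishes only on $Y$. For fixed $t$, consider the vector field on $\{x\ne0\}$, depending on $\sigma\in[0,1]$,
$$-\Big(\sum_it_i\,\partial_{t_i}F\Big)\frac{\overline{\partial_xF}}{|\partial_xF|^2},$$
where the derivatives are evaluated at $(x,\sigma t)$. It is smooth, and by (c) its norm is $O(|t||x|)$. So its flow exists up to time $1$ near the origin, extends continuously to $0$, and moves $x$ by $O(|t||x|)$. The function $F(x,\sigma t)$ is constant along the trajectories. We take for $h_t$ the inverse of the time $1$ map.

If (iv) holds, then $h_{t_i}(x_i)$ is tangent to $x_i$ whenever $(x_i,t_i)\to0$. Tangency is an equivalence relation, so (v) holds.

The implication from (v) to (c) is the case $G(x,t)=f_0(x)$ of the last assertion, which we now prove. Each $f_t$ is topologically right equivalent to $g_t$, so $\mu(f_t)$ is constant. A family with constant finite Milnor number is equimultiple (\cite{BP}, Theorem 1.1). Therefore $F$ satisfies (c) by Theorem \ref{Invariance}. \endproof

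\begin{corollary}
Two quasiconformally right equivalent isolated singularities have the same multiplicity. Let $F$ and $G$ be families of isolated singularities with $F=G\circ H$, where the maps $h_t$ fix $0$ and are $K$-quasiconformal on a fixed ball, with $K$ independent of $t$. Then $F$ is Whitney equisingular if and only if $G$ is.
\end{corollary}
\proof On a smaller ball, the maps $h_t$ are quasisymmetric with a distortion function that depends only on $K$ and $n$ (\cite{Heinonen}, Theorem 11.14). So $|x_i-y_i|/|x_i|$ tends to $0$ if and only if $|h_{t_i}(x_i)-h_{t_i}(y_i)|/|h_{t_i}(x_i)|$ does. Theorems \ref{Mult} and \ref{MainTh} apply. \endproof

Let us see how the Brian\c{c}on-Speder family $F=z^5+ty^6z+y^7x+x^{15}$ fits in. It is weighted homogeneous and topologically right-trivial. On the surface $x=0$, $t=-5z^4/y^6$, we have $F=-4z^5$, and the gradient of $f_t$ is $(y^7,-30z^5/y,0)$. The arcs on this surface with $|z|=|y|^b$, $3/2<b\le8/5$, show that $Q(F)$ contains all rational numbers in $]15/2,8]$. So no right trivialization of this family preserves tangency.

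Formula (3) also gives a result for analytic sets of any codimension, with no function to preserve, under a stronger hypothesis on the homeomorphism.

\begin{theorem}\label{Sets}
Let $(X,0)\subset(\C^n\times\C^p,0)$ be a complex analytic germ of pure dimension that contains $Y=\{0\}\times\C^p$, and let $X_0$ be its fibre over $t=0$. Assume that there is a germ of homeomorphism $X\to X_0\times\C^p$, $(x,t)\mapsto(h_t(x),t)$, with $|h_t(x)-x|=o(|x|)$ as $(x,t)\to0$. Then the pair $(X_{\rm reg}\setminus Y,Y)$ satisfies the Whitney conditions at $0$.
\end{theorem}
\proof Let $(x(\tau),t(\tau))$ be an analytic arc in $X_{\rm reg}\setminus Y$ tending to $0$. Put $q=\ord x$ and $v=\lim\tau^{-q}x(\tau)$. By curve selection, it is enough to prove that every limit $(\xi,\eta)$ of conormal vectors to $X$ along such an arc satisfies $\eta=0$ and $\langle v,\xi\rangle=0$.

Let $Z_\tau=\{(x,u)\ \vert\ (\tau^qx,t(\tau)+\tau^qu)\in X\}$, and let $\psi$ be the specialization of the functions $\iota_{Z_\tau}$. The rescaled homeomorphisms $Z_\tau\to(\tau^{-q}X_0)\times\C^p$ and their inverses move bounded points by an amount that tends to $0$. The argument with four balls in Lemma \ref{Transport}, applied to intersection cohomology, shows that $\psi$ is also the specialization of the functions $\iota$ of the sets $(\tau^{-q}X_0)\times\C^p$. So $\psi$ is invariant under the dilations of $x$ and the translations of $u$. Hence $\eta=0$ and $\langle x,\xi\rangle=0$ on ${\rm CC}(\psi)$.

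The intersection complex is perverse, so the cycle $(-1)^{\dim X}{\rm CC}(\iota_{Z_\tau})$ is effective \cite{KS}. It contains $T^*_{Z_\tau}$. Therefore there is no cancellation in (3), and our limit covector at $(v,0)$ lies in the support of ${\rm CC}(\psi)$. \endproof

We close with two remarks. First, if $Y$ is a stratum of a complex Whitney stratification of $X$, then a homeomorphism as in Theorem \ref{Sets} exists. Indeed the stratification satisfies Verdier's condition \cite{Teissier2}, and his rugose trivialization \cite{Verdier} moves $x$ by $O(|t||x|)$. So Theorem \ref{Sets} is a converse to Verdier's isotopy theorem.

Second, under condition (v) of Theorem \ref{MainTh}, the set $Y$ is a Verdier stratum of $F^{-1}(0)$. By \cite{ComteMerle} and \cite{Dutertre}, the polar invariants of $F^{-1}(0)$ and the densities of its Lipschitz-Killing measures are then continuous along $Y$, although the trivialization is not assumed to respect linear sections, volume or curvature.

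\end{document}
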